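\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CI}{\mathbf C}\newcommand{\RI}{\mathbf R}\newcommand{\ZI}{\mathbf Z}
\newcommand{\G}{\Gamma}\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\grad}{grad}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Id}{Id}

\title{Every Artin group has property RD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated Artin group has the rapid decay property (RD).

The spherical and Euclidean types follow from a Haagerup inequality for graded Garside groups. The other irreducible types are treated by induction, through an action on a CAT($-1$) complex. To obtain this action we show that spherical Deligne complexes are CAT(1), as conjectured by Charney and Davis.
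\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite set and $(m_{st})$ a Coxeter matrix on $S$. The Artin group $A_S$ is generated by $S$, with one relation
\[
sts\cdots=tst\cdots\qquad(m_{st}\text{ letters on each side})
\]
for each pair $s\neq t$ with $m_{st}<\infty$. Adding the relations $s^2=1$ gives the Coxeter group $W_S$. The braid groups are the case where $W_S$ is a symmetric group. By van der Lek \cite{vdL}, $A_T$ embeds in $A_S$ for $T\subset S$, and $A_T\cap A_{T'}=A_{T\cap T'}$.

Let $C_S$ be the matrix with zero diagonal and off-diagonal entries $\cos(\pi/m_{st})$. A connected Coxeter diagram is \emph{spherical}, \emph{Euclidean} or \emph{indefinite} according as $I-C_S$ is positive definite, singular positive semidefinite, or indefinite. Some Artin groups act geometrically on CAT(0) spaces, and this was the starting point of Barr\'e and Pichot's study of $B_4$ \cite{BP}. Others admit no such action \cite{OAI}.

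\subsection{Property RD}
For a finitely supported function $f$ on a group $G$, write $\|f\|_*$ for its norm as a convolution operator on $\ell^2(G)$. The group has \emph{property RD} with respect to a length if there is a polynomial $P$ such that
\[
\|f\|_*\le P(r)\|f\|_2
\]
whenever $f$ is supported in the ball of radius $r$. When no length is named, we mean a word length. Our main result is the following.

\begin{theorem}\label{main}
Every finitely generated Artin group has property RD.
\end{theorem}

This was known for free groups \cite{Haa}, $B_3$ \cite{Jol}, $B_4$ \cite{BP}, all braid groups \cite{BM}, right-angled Artin groups \cite{CR}, and Artin groups of large type under a condition that includes the extra-large ones \cite{CHR}. See \cite{Cha} for a survey.

The proof has two analytic steps. For the first, call $\G$ a \emph{graded Garside group} if it carries
\begin{itemize}
\item a left-invariant partial order which is a lattice;
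\item an element $\Delta>1$ such that $x\mapsto x\Delta$ is an order automorphism;
\item a homomorphism $\ell:\G\to\ZI$ such that $a\le\Delta^{\ell(a)}$ for all $a\geq1$.
\end{itemize}
The least $r\geq 0$ with $\Delta^{-r}\le g\le\Delta^r$ is a length $|g|$ on $\G$. Its balls may be infinite.

\begin{theorem}\label{garside}
A graded Garside group has property RD with respect to $|\cdot|$, with a polynomial that depends only on $\ell(\Delta)$.
\end{theorem}

The second step is a combination theorem.

\begin{theorem}\label{comb}
Let a finitely generated group $G$ act by simplicial isometries, with finitely many orbits of simplices, on a piecewise hyperbolic CAT($-1$) simplicial complex. Suppose that each vertex stabilizer $G_v$ is finitely generated and has property RD. Suppose also that there is a map $\pi_v:G\to G_v$, Lipschitz for word metrics, with $\pi_v(ax)=a\pi_v(x)$ for $a\in G_v$. Then $G$ has property RD.
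\end{theorem}

\subsection{The curvature of Artin complexes}
Let $\sigma$ be a simplex whose facets are indexed by $S$. The \emph{Artin complex} $\cA_S$ is obtained from $A_S\times\sigma$ by identifying $(a,x)$ with $(a',x)$ when $a^{-1}a'\in A_J$, where $J$ is the set of facets containing $x$. It is a simplicial complex whose links are the $\cA_J$, $J\subsetneq S$. It is simply connected if $|S|\geq3$, since each defining relation involves only two generators \cite[II.12]{BH}.

\begin{theorem}\label{curv}
\begin{enumerate}
\item If $W_S$ is finite and $\sigma$ is the spherical simplex with dihedral angles $\pi/m_{st}$, then $\cA_S$ is CAT(1).
\item If $S$ is connected and indefinite, there is a compact hyperbolic simplex $\sigma$ for which $\cA_S$ is CAT($-1$).
\end{enumerate}
\end{theorem}

Part (1) was conjectured by Charney and Davis \cite{CD}, and proved for $B_4$ by Charney \cite{Ch}. We deduce it from the real reflection group case of a conjecture of Allcock \cite{All}, which is contained in Proposition \ref{cat0}. Recently Panov and Petrunin \cite{PP} excluded geodesic loops in the braid case, and Hoda and Huang \cite{HH} built nonpositively curved complexes when all irreducible spherical parabolic subgroups have type $A$, $B$ or $I_2$.

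We take from the postscript of \cite{PP} the idea of following a short closed geodesic along a family of metrics. Our family is the one of Couwenberg, Heckman and Looijenga \cite{CHL}. The main point is an inequality, Proposition \ref{key}, which shows that this family is decreasing.

Sections \ref{srd} and \ref{sproof} prove Theorems \ref{garside} and \ref{comb}, and deduce Theorem \ref{main} from them and Theorem \ref{curv}. Section \ref{sapp} gives applications. Sections \ref{sloops} and \ref{scurv}, which are independent of the earlier ones, prove Theorem \ref{curv}. The letters $c$ and $C$ also denote positive constants, which may change from line to line.

\section{Property of rapid decay}\label{srd}

Most proofs of property RD find a centre for each triangle, among polynomially many candidates determined by any one side \cite{CR,BM,Sap}. We attach centres to paths instead. Ma, Tiwari and Yu \cite{MTY} localize a convolution operator and label its paths in order to prove subexponential decay for cocompact lattices. We share these two devices with them. To reach polynomial bounds, we use paths of bounded length and the lemma below.

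At the cost of a factor 2, it suffices to consider finitely supported $f\geq0$ with $f(g^{-1})=f(g)$. Put $F(x,y)=f(x^{-1}y)$ and $\lambda=\|f\|_*$. Then $\lambda$ is the supremum of $\ip{F\xi}{\xi}$ over finitely supported unit vectors $\xi\geq0$, and
\begin{equation}\label{power}
\|f^{*k}\|_2\le\lambda^{k-1}\|f\|_2 .
\end{equation}
The \emph{weight} of a path $P=(x_0,\dots,x_k)$ in $G$ is $f(P)=\prod_i F(x_{i-1},x_i)$.

Let $F'$ be a nonzero, finitely supported, symmetric matrix with $0\le F'\le F$ entrywise. Let $\mu$ be its norm and $\xi\geq0$ a unit eigenvector for $\mu$. The transition probabilities $F'(x,y)\xi(y)/\mu\xi(x)$ define a reversible Markov chain with stationary law $\xi^2$, which we call \emph{the chain of $F'$}. It satisfies
\begin{equation}\label{chain}
\mathbf P(P)\le\mu^{-k}\,\xi(x_0)f(P)\xi(x_k).
\end{equation}

\begin{lemma}\label{settle}
Consider a stationary reversible Markov chain on a finite set. Suppose that each path $P$ has a centre $c(P)$ in a metric space and a size $s(P)$ in a fixed interval of length $B^2$, both invariant under reversal. Assume that
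\[
d(c(P'),c(P))^2\le s(P)-s(P')
\]
when $P'$ is either half of $P$. Then for every integer $J\geq1$ there are $k\in[1,2^J]$ and a function $b$ on the states such that, with probability at least $1/2$, both $b(x_0)$ and $b(x_k)$ lie within $4B/\sqrt J$ of $c(x_0,\dots,x_k)$.
\end{lemma}

\begin{proof}
Let $s_k$ be the expected size of a path with $k$ steps. Some $k=2^j$ with $0\le j<J$ has $s_{2k}-s_k\le B^2/J$. The centres $c^-,c^+$ of the two halves of $(x_{-k},\dots,x_k)$ then satisfy $\mathbf E\,d(c^-,c^+)^2\le4B^2/J$. Given $x_0$, they are independent and have the same law. So we can choose $b$ with $\mathbf E\,d(c^+,b(x_0))^2\le4B^2/J$. By reversibility the same bound holds for $b(x_k)$. Now apply Markov's inequality twice.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}

\subsection{Cutting a Garside group}
Let $\G$ be a graded Garside group and $m=\ell(\Delta)$. We use its real version, as in Haettel \cite{Hae}. Let $L$ be the set of nondecreasing right-continuous step functions $x:\RI\to\G$ with $x(t+1)=x(t)\Delta$. This is a lattice for the pointwise order, and $\RI$ acts on it by $x^s(t)=x(t+s)$. Put
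\[
\ell(x)=\int_0^1\ell(x(t))\,dt,\qquad \delta(x,y)=\min\{s: y\le x^s\},\qquad d(x,y)=\max\{\delta(x,y),\delta(y,x)\}.
\]
Then $\ell(x^s)=\ell(x)+ms$, the function $\delta$ satisfies the triangle inequality, and $d$ is a metric. Joins and meets are 1-Lipschitz for the sup metric on pairs, and $\ell$ is $m$-Lipschitz. The embedding $g\mapsto(t\mapsto g\Delta^{\lfloor t\rfloor})$ gives $d(g,g')=|g^{-1}g'|$. Moreover
\begin{equation}\label{colip}
x\le y\ \Longrightarrow\ d(x,y)\le\ell(y)-\ell(x).
\end{equation}
Indeed, suppose $y(t)\not\le x(t+s)$, and put $n(u)=\ell(y(u))-\ell(x(u))$. For $u\in[t,t+1)$ we have $y(t)\le y(u)\le x(u+n(u))$. Hence $n(u)\geq\lfloor t+s-u\rfloor+1$, and the right side has integral $s$ over $[t,t+1)$.

Fix $o\in L$ and $\rho>0$. For $x\in L$ define
\[
z_x(t)=(x\vee o^t)\wedge x^\rho,\qquad u_x(t)=\ell(z_x(t))-\ell(x)\in[0,m\rho].
\]
The function $u_x(t)$ is nondecreasing and $m$-Lipschitz in $t$, and $2m$-Lipschitz in $x$. The next lemma says that it detects long geodesics.

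\begin{lemma}\label{light}
There is $M=M(m)\geq 2$ with the following property. If $y_0,\dots,y_M\in L$ satisfy $\delta(y_j,y_{j+1})\le\rho$ and $\sup|u_{y_j}-u_{y_0}|\le\rho/8$ for all $j$, then $\delta(y_0,y_M)\le(M-1)\rho$.
\end{lemma}

\begin{proof}
Suppose not. Then $(j-i-1)\rho<\delta(y_i,y_j)\le(j-i)\rho$ for all $i<j$. The points
\[
w_{ij}=y_i\vee y_j^{-(j-i-1)\rho}
\]
lie between $y_i$ and $y_i^\rho$, and decrease as $j$ increases. Colour the pair $i<j$ by the integer part of $4(\ell(w_{ij})-\ell(y_i))/\rho$. For $M$ large, Ramsey's theorem gives a monochromatic set of $2m+3$ indices. Let $k$ be the largest of them. For $i<j<k$ in this set, \eqref{colip} gives $w_{ij}\le w_{ik}^{\rho/4}$.

The function $t\mapsto\delta(y_i\vee o^t,y_k)$ is continuous and nonincreasing, and goes from $\delta(y_i,y_k)$ to $-\infty$. Choose $t_i$ where it equals $(k-i-1)\rho$. Then $w_{ik}\le y_i\vee o^{t_i}$, so $w_{ij}\le(y_i\vee o^{t_i})^{\rho/4}$. This implies
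\[
\delta(y_i\vee o^{t_i},y_j\vee o^{t_i})\le(j-i-\tfrac34)\rho .
\]
By the triangle inequality,
\[
\delta(z_{y_j}(t_i),y_k)\geq\delta(y_j\vee o^{t_i},y_k)\geq(k-j-\tfrac14)\rho .
\]
In particular $t_i<t_j$. On the other hand $w_{jk}\le z_{y_j}(t_j)$, so $\delta(z_{y_j}(t_j),y_k)\le(k-j-1)\rho$. Hence $z_{y_j}(t_i)$ and $z_{y_j}(t_j)$ are at least $3\rho/4$ apart. By \eqref{colip}, $u_{y_j}$ increases by at least $3\rho/4$ on $[t_i,t_j]$, and so $u_{y_0}$ increases by at least $\rho/2$ there. There are $2m+1$ such consecutive intervals, which contradicts $0\le u_{y_0}\le m\rho$.
\end{proof}

\begin{proposition}\label{cut}
There is $K=K(m)$ with the following property. Consider a finite graph with nonnegative edge weights, whose vertices are placed in $L$ so that every edge has length at most $r$. Then one can delete edges carrying at most half of the total weight so that each remaining component has diameter at most $Kr$ in $L$.
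\end{proposition}

\begin{proof}
We may assume $r>0$. Put $\theta=1-1/M$.

\emph{Shortening the edges.} Suppose that the vertices lie within $2R$ of $o$, and let $\rho\le R$ be a positive integer multiple of $r$. All the functions $u_x$ agree outside $[-2R,3R]$. Take a grid of mesh $\rho/32m$ in this interval. For each grid point $t$, divide $\RI$ into intervals of length $\rho/16$ with a uniformly random offset, and delete the edges $xy$ for which $u_x(t)$ and $u_y(t)$ fall into different intervals. An edge is deleted with probability at most $CRr/\rho^2$. Fix an outcome in which at most this fraction of the weight is deleted.

On each remaining component we have $\sup|u_x-u_y|\le\rho/8$. Split a path of the component into blocks of $M\rho/r$ edges, and apply Lemma \ref{light} to each complete block. This gives
\[
\delta(x,y)\le\theta r\dist(x,y)+\rho,
\]
where $\dist$ is the graph distance. Move each vertex $x$ to
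\[
\Phi(x)=\bigvee_y y^{-\theta r\dist(x,y)},
\]
where $y$ runs over its component. Then $x\le\Phi(x)\le x^\rho$, and the edges now have length at most $\theta r$.

\emph{Halving the diameter.} Consider a component of diameter at most $R$, and let $o$ be one of its points. Put $\varepsilon=(1-\theta^{1/4})/8$ and assume $r\le\varepsilon R$. Repeat the previous step with $r_j=\theta^jr$ and with $\rho_j$ a multiple of $r_j$ between $\frac12\varepsilon R\theta^{j/4}$ and $\varepsilon R\theta^{j/4}$. Each vertex moves by at most $\sum\rho_j\le R/8$ in total. The fraction of weight deleted is at most $\sum CRr_j/\rho_j^2\le C'r/R$. Since the graph is finite, after finitely many steps the components have diameter at most $R/4$ in the new positions. They therefore have diameter at most $R/2$ in the original ones.

Apply this to all components for $R=2^jKr,2^{j-1}Kr,\dots,2Kr$, starting with $j$ large. The total fraction deleted is at most $C'/K$. Take $K\geq\max(2C',1/\varepsilon)$.
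\end{proof}

\subsection{Proof of Theorem \ref{garside}}
Let $N(r)$ be the supremum of $\|f\|_*/\|f\|_2$ over finitely supported $f\neq0$ with support in the ball of radius $r$. We have $N(0)=1$. It suffices to show that $N(r)\le C\,N(\lfloor r/2\rfloor)$ for integers $r\geq1$, with $C$ depending only on $m$.

Let $f$ be as in Section \ref{srd}, supported in the ball of radius $r$. Choose a finitely supported unit vector $\xi\geq0$ with $\ip{F\xi}{\xi}\geq\lambda/2$. Apply Proposition \ref{cut} to the weights $F(x,y)\xi(x)\xi(y)$. We find a finite set $U$ of diameter at most $Kr$ such that the restriction $F'$ of $F$ to $U$ has norm $\mu\geq\lambda/4$. From now on $\xi$ is the eigenvector defining the chain of $F'$.

Give a path the centre $c(P)=x_0\vee\dots\vee x_k\in\G$ and the size $B\,\ell(c(P))$, where $B=2mKr$. Lemma \ref{settle} applies, by \eqref{colip}. Choose $J=J(m)$ so large that $e=\lfloor4B/\sqrt J\rfloor$ always satisfies $(4K+4)e\le r/2$. Call a path \emph{good} if $b(x_0)$ and $b(x_k)$ are within $e$ of its centre. Since distances in $\G$ are integers, good paths have probability at least $1/2$.

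Now place each state $x$ at $b(x)$. Let each good path be an edge between its endpoints, weighted by its probability. Proposition \ref{cut} partitions the states into sets $U_i$, with $b(U_i)$ of diameter at most $2Ke$, such that with probability at least $1/4$ the path is good and has both ends in the same $U_i$. For some $i$, the contribution of $U_i$ is at least $\frac14\|\xi1_{U_i}\|_2^2>0$.

Let $\eta$ be the unit vector proportional to $\xi1_{U_i}$, and let $Z$ be the $e$-neighbourhood of $b(U_i)$ in $\G$. Below, $P$ runs over the $k$-step paths of positive weight that start at $1$, and $g_P$ is the endpoint of $P$. Since $c(xP)=xc(P)$, inequality \eqref{chain} gives
\[
\frac{\mu^k}4\le\sum_Pf(P)\psi(P),\qquad\text{where }\ \psi(P)=\sum_{x:\ xc(P)\in Z}\eta(x)\eta(xg_P).
\]
Put $\Lambda=\{\gamma\in\G:\gamma Z\cap Z\neq\emptyset\}$. If $x$ and $x'$ both occur in $\psi(P)$, then $x'x^{-1}\in\Lambda$. Hence $\psi(P)^2\le\Psi(g_P)$, where
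\[
\Psi(g)=\sum_{\gamma\in\Lambda}\sum_x\eta(x)\eta(\gamma x)\eta(xg)\eta(\gamma xg).
\]
As $Z$ has diameter at most $(2K+2)e$, the set $\Lambda$ is conjugate into the ball of radius $\lfloor r/2\rfloor$. By duality,
\[
\sum_g\Psi(g)=\sum_{\gamma\in\Lambda}\ip{\gamma\eta}{\eta}^2\le N(\lfloor r/2\rfloor)^2 .
\]
The Cauchy--Schwarz inequality and \eqref{power} now give
\[
\frac{(\lambda/4)^k}{4}\le\sum_gf^{*k}(g)\Psi(g)^{1/2}\le N(\lfloor r/2\rfloor)\,\lambda^{k-1}\|f\|_2 .
\]
Since $k\le2^J$, this is the required inequality.\qed

\subsection{Proof of Theorem \ref{comb}}
Let $Y$ be the complex, fix $o\in Y$, and write $\bar x=xo$. Each point lies in at most $n=\dim Y+1$ open stars of vertices. As there are finitely many shapes of simplices, there is $\varepsilon>0$ such that every set of diameter at most $\varepsilon$ lies in one open star. Let $f$ be as in Section \ref{srd}. Let $r\geq1$ be an integer bounding both the word length of $g$ and $d(o,go)$ on the support of $f$.

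\emph{Localization.} If $F(x,y)>0$, let $j$ be the integer part of the Gromov product of $\bar x$ and $\bar y$ at $o$. For a given $x$ there are at most $r+2$ possible values of $j$. Let $q_j(x)$ be the point of $[o,\bar x]$ at distance $\max(j-c,0)$ from $o$. If the constant $c$ is large, comparison with the hyperbolic plane gives $d(q_j(x),q_j(y))\le\varepsilon$. Also, $q_j(x)$ is at bounded distance from $[\bar x,\bar y]$.

For each integer $j$ and vertex $v$, let $F_{j,v}$ retain the entries of $F$ with index $j$ for which $q_j(x)$ and $q_j(y)$ both lie in the open star of $v$. Then $F\le\sum F_{j,v}$, and each $x$ occurs in at most $n(r+2)$ of these matrices. So $\lambda\le n(r+2)\sup\|F_{j,v}\|$. Hence there are a finitely supported symmetric $F'\le F$ of norm $\mu\geq\lambda/Cr$, and a vertex $v_0$, such that $[\bar x,\bar y]$ passes within $C$ of $v_0$ whenever $F'(x,y)>0$.

\emph{Centres.} Call \emph{marks} of the pair $\{x,y\}$ the points of $[\bar x,\bar y]$ at integer distance from one of its ends. There are at most $2r+2$ of them. For each pair with $F'(x,y)>0$ select a mark within $C$ of $v_0$. The centre of a path of the chain of $F'$ is the circumcentre of its selected marks, and its size is their squared circumradius. The hypothesis of Lemma \ref{settle} follows from strong convexity of the squared distance, with $B$ independent of $f$ and $r$. Fix $J$ with $8B/\sqrt J\le\varepsilon$. With probability at least $1/2$, the points $c(P)$, $b(x_0)$ and $b(x_k)$ lie in a common open star.

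For any $k$-step path $P$ in $G$ of positive weight, let $\mathcal V(P)$ be the set of vertices whose open star contains the circumcentre of some choice of one mark for each step. This set depends equivariantly on $P$ and has at most $D=n(2r+2)^k$ elements. Let $K_v(x,y)$ be the total weight of the paths from $x$ to $y$ with $v\in\mathcal V(P)$. Let $\xi_v$ be the restriction of $\xi$ to the states $x$ with $b(x)$ in the open star of $v$. By \eqref{chain},
\begin{equation}\label{lower}
\mu^k/2\le\sum_v\ip{K_v\xi_v}{\xi_v}\le n\sup_v\|K_v\| .
\end{equation}

\emph{The stabilizers.} To bound $\|K_v\|$ we may take $v$ in a finite set of orbit representatives. The kernel $K_v$ is $G_v$-invariant. Divide it into blocks along the fibres of $\pi_v$. The block indexed by $(a,a')$ has Hilbert--Schmidt norm $\varphi(a^{-1}a')$, for a function $\varphi$ on $G_v$ supported in a ball of radius $Ckr$. Thus $\|K_v\|\le\|\varphi\|_*\le P_0(kr)\|\varphi\|_2$ for a fixed polynomial $P_0$. The vertices $x^{-1}v$, for $x\in\pi_v^{-1}(1)$, are distinct. Therefore
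\[
\|\varphi\|_2^2=\sum_{x\in\pi_v^{-1}(1)}\sum_gK_{x^{-1}v}(1,g)^2\le\sum_g\Big(\sum_{v'}K_{v'}(1,g)\Big)^2\le D^2\|f^{*k}\|_2^2 .
\]
With \eqref{power} and \eqref{lower} this gives $\lambda\le2n(Cr)^kD\,P_0(kr)\|f\|_2$. Since $k\le 2^J$, the bound is polynomial in $r$.\qed

\subsection{The induction}
We prove Theorem \ref{main} by induction on $|S|$, assuming Theorem \ref{curv}. Property RD is stable under finite direct products \cite{Jol,Cha}, so we may assume that the diagram is connected.

If $S$ is spherical, $A_S$ is a graded Garside group, with $\ell$ the exponent sum \cite{BS,Del}. If $S$ is Euclidean, then either $A_S$ is free of rank 2, and \cite{Haa} applies, or we use the theorem of McCammond and Sulway \cite[Theorems A--C]{MS}: $A_S$ embeds in the Garside group defined by a balanced lattice interval in a crystallographic group. The generators of that Garside group divide $\Delta$. They have weights in a finite set of positive rationals, and its relations are homogeneous for these weights. Clearing denominators gives $\ell$. In both cases $|\cdot|$ is bounded on $A_S$ by a multiple of the word length, so Theorem \ref{garside} applies.

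If $S$ is indefinite, then $A_S$ acts on the CAT($-1$) complex $\cA_S$. The vertex stabilizers are conjugates of groups $A_T$ with $T\subsetneq S$, and have property RD by induction. The maps $\pi_v$ come from the retraction $A_S\to A_T$ of Godelle--Paris and Charney--Paris \cite{GP,CP}, which has the following description \cite{BlP}. In a word $s_1^{\epsilon_1}\cdots s_q^{\epsilon_q}$, let $w_j$ be the shortest element of the coset $W_Ts_1\cdots s_j$. Replace the $j$-th letter by $t^{\epsilon_j}$ if $t=w_{j-1}s_jw_{j-1}^{-1}$ belongs to $T$, and delete it otherwise. The resulting element of $A_T$ depends only on the given element of $A_S$. From this description the map is 1-Lipschitz and commutes with left multiplication by $A_T$. Theorem \ref{comb} completes the proof.\qed

\section{Some applications of property RD}\label{sapp}

The following are standard consequences of Theorem \ref{main}; see \cite{Jol,Laf,Cha} and \cite[Section 4]{BP}.

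\begin{corollary}
Let $A$ be a finitely generated Artin group.
\begin{enumerate}
\item For large $s$, the Sobolev space $H^s(A)$ is a dense subalgebra of $C^*_r(A)$, stable under holomorphic functional calculus. The two algebras have the same $K$-theory.
\item There is one polynomial that bounds the number of elements of length at most $r$ in every amenable subgroup of $A$. In particular, finitely generated amenable subgroups are virtually nilpotent.
\item The spectral radius of $a\in\CI A$ on $\ell^2(A)$ is $\lim_k\|a^{*k}\|_2^{1/k}$. For any finite generating set, the radius of convergence of the operator growth series is the square root of that of the ordinary growth series.
\end{enumerate}
\end{corollary}

\section{Short loops}\label{sloops}

A loop is \emph{short} if its length is less than $2\pi$, and \emph{shrinkable} if it is null-homotopic through short loops. We use two facts about a complete, locally CAT(1) length space $Y$:
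\begin{itemize}
\item[(S1)] a shrinkable loop is null-homotopic through loops no longer than itself;
\item[(S2)] if every short loop is shrinkable, then $Y$ is CAT(1).
\end{itemize}
For compact $Y$ they are due to Bowditch \cite{Bow}. In general, (S2) is the Hadamard--Cartan theorem of \cite[Chapter 9]{AKP}. Its proof shows that a shrinkable loop is majorized by a convex domain of the round sphere, and contracting this domain gives (S1).

\begin{lemma}\label{persist}
Let $(d_t)_{t\in[a,b]}$ be complete, locally CAT(1) length metrics on a set $Y$, with $d_t\le e^{C|t-s|}d_s$. Suppose that for $s\le t$ with $t-s$ small there are $e^{C(t-s)^2}$-Lipschitz maps $\psi_{s,t}:(Y,d_s)\to(Y,d_t)$, continuous in $t$, with $\psi_{s,s}=\Id$. If $(Y,d_a)$ contains an unshrinkable loop $\gamma$ of length less than $l<2\pi$, then so does $(Y,d_b)$. If every $\psi_{s,t}$ is the identity, one can take the same loop.
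\end{lemma}

\begin{proof}
Let $\gamma$ be $d_s$-unshrinkable, of length at most $l$, and let $t-s$ be small in terms of $l$ and $C$. The loops $\psi_{s,\tau}\gamma$, for $s\le\tau\le t$, are $d_s$-short. So $\psi_{s,t}\gamma$ is $d_s$-unshrinkable. If it were $d_t$-shrinkable, the homotopy given by (S1) would consist of $d_s$-short loops, a contradiction. Iterate along a subdivision of $[a,b]$. The product of the Lipschitz constants tends to 1 with the mesh.
\end{proof}

\section{Proof of Theorem \ref{curv}}\label{scurv}

\subsection{The Dunkl metrics}
Let $W$ be a finite irreducible Coxeter group of rank $n$ and Coxeter number $h$. Let $V$ be its complexified reflection representation and $V^\circ$ the complement of the mirrors. For each mirror $H$, let $\alpha_H$ be a defining linear form and $P_H$ the orthogonal projection onto $H^\perp$. Then $\sum_HP_H=\frac h2\Id$. At $z\in V^\circ$ put
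\[
\Omega(v)=\sum_H\frac{\alpha_H(v)}{\alpha_H(z)}P_H,\qquad\nabla=d-\kappa\Omega,\qquad p=1-\frac{\kappa h}2 .
\]
The expression $\Omega(v)w$ is symmetric in $v$ and $w$. We use the following result of Couwenberg, Heckman and Looijenga.

\begin{theorem}[{\cite[Sections 2 and 3]{CHL}}]
The connection $\nabla$ on $TV^\circ$ is flat and torsion free. If $n\geq2$, there are $W$-invariant parallel Hermitian forms $\ip{\cdot}{\cdot}$, real-analytic in $\kappa\in[0,2/h]$ and equal to the standard form for $\kappa=0$. They are positive definite for $\kappa<2/h$. For $\kappa=2/h$ the form is positive semidefinite, with kernel spanned by the Euler field $z$.
\end{theorem}

For $n=1$ we take $|z|^{-2\kappa}|dz|^2$, with $0\le\kappa<1$. Hermitian forms are linear in their first variable.

We have $\nabla z=p\Id$. For $\kappa<2/h$ put
\[
g=\operatorname{Re}\ip{\cdot}{\cdot},\qquad E=z/p,\qquad N=\ip EE .
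\]
Then $\nabla E=\Id$ and $N(\lambda z)=|\lambda|^{2p}N(z)$. So $(V^\circ,g)$ is a flat metric cone over the hypersurface $\{N=1\}$, with radius $\sqrt N$. Estimates below are uniform on compact sets of parameters.

We first need a local product decomposition. Versions of it appear in \cite{CHL,dBP}. We give a proof because we need the dependence on $\kappa$. Objects attached to a group $W_i$ carry the index $i$.

\begin{lemma}\label{chart}
Let $n\geq2$, $z_0\in V\setminus\{0\}$ and $\kappa_0\in[0,2/h]$. Write the stabilizer of $z_0$ as a product $W'=W_1\times\dots\times W_k$ of irreducible groups, and $V=V_0\oplus V_1\oplus\dots\oplus V_k$, where $V_0$ is the fixed space. For $\kappa$ near $\kappa_0$ there are $W'$-equivariant holomorphic coordinates $y=(y_0,\dots,y_k)$ centred at $z_0$, analytic in $\kappa$, in which:
\begin{enumerate}
\item $\nabla$ is the product of the trivial connection on $V_0$ and the connections of the $W_i$;
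\item $\ip{\cdot}{\cdot}$ is the sum of a constant form $\ip{\cdot}{\cdot}_0$ on $V_0$ and the forms of the $W_i$;
\item the Euler field is $z=p(y_0+\sum_{i\geq1}E_i)+a$, with $0\neq a\in V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h_i<h$, we have $0<p_i\le1$. Put $p_0=1$. Start with $y=z-z_0$. Near $0$, the connection $\nabla$ differs from the product connection by a holomorphic form. So covariant differentiation along the radial field $y$ is $y\cdot\partial-R+O(y)$, where $R=\bigoplus(1-p_i)\Id_{V_i}$ has eigenvalues in $[0,1)$.

The regular singular equation $\nabla_y\cE=y$, $\cE(0)=0$, therefore has a unique holomorphic solution. It is equivariant, and its linear part is $\sum y_i/p_i$. The vector-valued form $\nabla\cE-\Id$ is $\nabla$-closed and vanishes on the radial field. By Cartan's formula, its lowest homogeneous part, of degree $j\geq1$, is annihilated by $j-R$. Hence $\nabla\cE=\Id$.

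Give $V_i$ the weight $1/p_i\geq 1$. A nonzero equivariant polynomial map with values in $V_i$, $i\geq1$, must involve the variables of $V_i$. So a multihomogeneous equivariant map of degree at least 2, with values in any $V_i$, has weight at least $1+1/p_i$. Thus there are no equivariant resonances. The equivariant Poincar\'e--Dulac theorem linearizes $\cE$, analytically in $\kappa$.

This change of coordinates preserves each mirror $H$ through $z_0$, and its differential commutes with $P_H$ along $H$. So $\nabla$ still differs from the product connection by a holomorphic tensor. This tensor is equivariant and invariant under the flow of $\cE$. It vanishes by the same count of weights, which proves (1).

The form $\ip{\cdot}{\cdot}$ differs from a nondegenerate product form by a parallel, $W'$-invariant field of endomorphisms. The exponents of its equation along a mirror are $0$ and $\pm\kappa$, so being single-valued it extends holomorphically. It is constant by the radial equation, because the eigenvalues of $\operatorname{ad}R$ lie in $(-1,1)$. By Schur's lemma it preserves the $V_i$ and is scalar on those with $i\geq1$. In the same way, an invariant parallel vector field is a constant element of $V_0$, which gives (3). The scalars are positive, even for $\kappa=2/h$, where the kernel is spanned by $a$. Rescaling the $y_i$ gives (2).
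\end{proof}

For $\kappa<2/h$ we obtain, in these charts,
\begin{equation}\label{Nloc}
N=\sum_{i\geq1}N_i+\ip{y_0+a/p}{y_0+a/p}_0 .
\end{equation}
By induction on the rank and homogeneity, $N$ extends continuously to $V$ and vanishes only at $0$. Likewise the metric completion of $V^\circ$ is $V$, and the hypersurface $\{N=1\}$ has finite diameter.

Let $D=\prod_H\alpha_H^2$. The next lemma concerns any product $V_0\oplus\dots\oplus V_k$ as above, with $\kappa<2/h_i$ for all $i$, and with a Euclidean metric on $V_0$.

\begin{lemma}\label{reg}
The following hold off the mirrors, near the origin of such a product.
\begin{enumerate}
\item An invariant holomorphic function or vector field defined near the origin is bounded, together with its first two covariant derivatives.
\item If $Z$ is an invariant smooth vector field, then $|Z\log|D||\le C\sup(|Z|+|\nabla Z|)$.
\end{enumerate}
\end{lemma}

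\begin{proof}
We use induction on the rank. On the unit sphere of an irreducible factor, both statements follow from Lemma \ref{chart}, compactness and the induction hypothesis. For (2), note that in a chart $D$ is the local discriminant times an invariant holomorphic unit, which is controlled by (1).

(1) Invariant holomorphic functions are holomorphic functions of $y_0$ and the basic invariants. Invariant holomorphic vector fields are combinations, with such coefficients, of constant fields on $V_0$ and the gradients of the basic invariants for the standard bilinear form. So we may consider homogeneous polynomial objects on one factor. Put $\rho=\sqrt N$. For a function of degree $e\geq2$, the norm of the $j$-th derivative scales as $\rho^{e/p-j}$. For a vector field of degree $e\geq1$ it scales as $\rho^{1+(e-1)/p-j}$. For $j\le2$ these exponents are nonnegative, except when $e=1$ and $j=2$. In that case the field is a multiple of $z$, and $\nabla^2z=0$.

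(2) Working on slices, we may again assume that there is one factor. Normalize the supremum to be 1. Fix $z_*\in V^\circ$. Consider parallel transport around the circle $e^{i\vartheta}z_*$, and along chosen paths from $z_*$ to each $wz_*$ followed by $w^{-1}$. These finitely many unitary maps have no common nonzero fixed vector: for $\kappa>0$ the first is a scalar different from 1, and for $\kappa=0$ the others give $W$. Rescaling the paths, we get $|Z|\le C\rho$ on the ray through $z_*$. The same bound then holds everywhere, since the unit sphere has finite diameter. So the dilates of $Z$ are bounded near the unit sphere, with bounded derivative, and the statement follows from that on the sphere.
\end{proof}

\subsection{A differential inequality}
For $\kappa<2/h$ put
\[
Q(v,w)=\ip{\Omega(v)w}{E},\qquad b=\frac h{2p}.
\]
Then $Q$ is symmetric and complex bilinear, and $Q(E,v)=b\ip vE$.

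\begin{proposition}\label{key}
For $0\le\kappa<2/h$ we have $|Q(v,v)|\le b\ip vv$ on $V^\circ$.
\end{proposition}

\begin{proof}
For $n=1$ there is equality. By continuity we may assume that $\kappa>0$, that $v\in V^\circ$, and that the line $z+\lambda v$ meets the mirrors at distinct parameters $\lambda_H$. On this line put $u=N$ and $w=\ip vv$. Writing $\partial=\partial/\partial\lambda$, we have
\[
\partial\bar\partial u=w,\qquad\partial^2u=-\kappa Q(v,v).
\]
By Lemma \ref{chart}, $w$ is comparable to $|\lambda-\lambda_H|^{-2\kappa}$ near $\lambda_H$, and both equations hold as distributions. At infinity, $w$ and $\partial^2u$ are $O(|\lambda|^{2p-2})$. Since $\kappa b=(1-p)/p$, we must show that $|\partial^2u|\le\frac{1-p}pw$.

The main step is to prove that, at every point $\lambda_0$ other than the $\lambda_H$,
\begin{equation}\label{frac}
\mathrm{p.v.}\int_\CI\frac{w(\lambda_0)-w(\lambda)}{|\lambda-\lambda_0|^{2+2p}}\,d^2\lambda\geq0 .
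\end{equation}
We may take $\lambda_0=0$. On the trivial bundle with fibre $V$ over the line, consider the metric $(\cdot,\cdot)=|\lambda|^{-2p}\ip{\cdot}{\cdot}$. Its Chern connection is flat, with $(1,0)$-part
\[
\nabla'=\partial-\kappa\sum_H\frac{P_H}{\lambda-\lambda_H}-\frac p\lambda .
\]

We construct a section $s$ with $\nabla's=v/\lambda$. Near $0$ there is a holomorphic solution $s_0$, with $s_0(0)=-v/p$. Cut it off outside a small disc, and look for $s=s_0+s_1$. For each constant vector $e\in V$, the function $c_e=(s_1,e)$ must satisfy
\[
\partial c_e=(v/\lambda-\nabla's_0,\,e).
\]
The right side vanishes near $0$. It is $O(|\lambda-\lambda_H|^{-2\kappa})$ near $\lambda_H$, and $O(|\lambda|^{-3})$ at infinity. Convolution with $1/\pi\bar\lambda$ defines $c_e$, hence $s_1$. The function $c_e$ is antiholomorphic near $0$, is $o(|\lambda-\lambda_H|^{-1})$ near $\lambda_H$, and is $O(|\lambda|^{-1})$ at infinity.

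Put $\tau=\bar\partial s$. Flatness gives $\nabla'\tau=0$. Therefore
\begin{equation}\label{stokes}
\bar\partial(v/\lambda,s)=w|\lambda|^{-2-2p},\qquad\partial(\tau,s)=(\tau,\tau).
\end{equation}
We integrate these identities over $\{|\lambda|>\epsilon\}$.

There is no boundary term at infinity. Indeed, in the frame $\lambda e$ the metric is smooth and nondegenerate there, by homogeneity, and the form $v\,d\lambda/\lambda$ is holomorphic. The section $s$ is bounded in this frame, hence smooth.

There is no boundary term at $\lambda_H$ either. Put $\zeta=\lambda-\lambda_H$. By Lemma \ref{chart} there is a holomorphic frame in which the metric is diagonal, with entries $|\zeta|^{-2\kappa},1,\dots,1$. The equation for $s$ and the bound on $c_e$ show that the first component of $s$ is $\zeta f_1+|\zeta|^{2\kappa}\bar f_2$, with $f_1,f_2$ holomorphic, and that the other components are smooth. So both $(v/\lambda,s)$ and $(\tau,s)$ are $o(|\zeta|^{-1})$.

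It remains to evaluate the terms at $0$. The mean of $(v,s)$ on the circle $|\lambda|=\epsilon$ is $-\epsilon^{-2p}w(0)/p+\overline{c_v(0)}+o(1)$. The first identity in \eqref{stokes} thus gives
\[
\int_{|\lambda|>\epsilon}\frac{w(\lambda)}{|\lambda|^{2+2p}}\,d^2\lambda=\frac\pi p\epsilon^{-2p}w(0)-\pi\overline{c_v(0)}+o(1).
\]
Hence the integral in \eqref{frac} equals $\pi\overline{c_v(0)}$. Near $0$ we have $s_1=|\lambda|^{2p}s_2$, where $s_2$ is smooth and $\ip{s_2}{e}=c_e$. It follows that $\bar\lambda(\tau,s)$ tends to $p\ip{s_2(0)}{-v/p}=-c_v(0)$. The second identity in \eqref{stokes} gives $\pi c_v(0)=\int(\tau,\tau)\geq0$. This proves \eqref{frac}.

Inequality \eqref{frac} says that $(-\Delta)^pw\geq0$ away from the $\lambda_H$, where $w=+\infty$. So $w$ is superharmonic of order $2p$ in the sense of M. Riesz. By the Riesz representation theorem \cite[Chapter I, \S6]{Lan}, such a nonnegative function is a constant plus the potential of a positive measure. As $w$ tends to $0$ at infinity,
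\[
w(\lambda)=\int|\lambda-\zeta|^{2p-2}\,d\nu(\zeta)\qquad\text{with }\nu\geq0 .
\]
Put
\[
q(\lambda)=\frac{p-1}p\int|\lambda-\zeta|^{2p-2}\,\frac{\overline{\lambda-\zeta}}{\lambda-\zeta}\,d\nu(\zeta).
\]
The two kernels are obtained by applying $\partial\bar\partial$ and $\partial^2$ to $|\lambda-\zeta|^{2p}/p^2$. So $\bar\partial q=\partial w=\bar\partial\partial^2u$. The function $q-\partial^2u$ is thus entire, and it tends to $0$ at infinity. We conclude that $|\partial^2u|=|q|\le\frac{1-p}pw$.
\end{proof}

\subsection{The metrics decrease to zero}
We compare the metrics for different $\kappa$ by a flow, as in Moser's method. A dot denotes $\partial/\partial\kappa$. Put
\[
X=-\tfrac14\grad\dot N-\tfrac b2E .
\]
Differentiating $\Hess N=2g$ gives $\Hess\dot N=2\dot g-2\operatorname{Re}Q$. Differentiating the homogeneity of $N$ gives $E\dot N=2\dot N-2bN$. Hence
\begin{equation}\label{flow}
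\dot N+XN=0,\qquad\dot g+\mathcal L_Xg=\operatorname{Re}Q-bg .
\end{equation}

\begin{lemma}\label{complete}
The flow of the time-dependent field $X$ on $V^\circ$ is defined between any two times in $[0,2/h)$.
\end{lemma}

\begin{proof}
We show by induction on the rank that, on bounded sets,
\begin{equation}\label{log}
|X|\le C,\qquad|X\log|D||\le C(1+|\log|D||).
\end{equation}
Since $N$ is constant along trajectories, Gronwall's lemma then confines each trajectory to a compact subset of $V^\circ$ over any compact time interval.

Let $\Phi_\kappa$ be a chart from Lemma \ref{chart}, and put $U=\dot\Phi\circ\Phi^{-1}$. This is an invariant holomorphic vector field. By \eqref{Nloc}, $\dot N$ is the sum of $\sum\dot N_i$, a quadratic polynomial in $y_0$, and $2g(U,E)$. The gradient of $g(U,E)$ is $U+(\nabla U)^*E$. By Lemma \ref{reg}(1), the invariant field $X-\sum X_i$ is therefore bounded, with bounded covariant derivative. Lemma \ref{reg} and the induction hypothesis give \eqref{log} on the unit sphere. In rank one the unit sphere meets no mirror, and this is immediate.

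For $\lambda>0$, the value of $X$ at $\lambda z$ is the dilate of $X+\frac h2(\log\lambda)E$ at $z$. As $E\log|D|$ is constant, \eqref{log} extends to bounded sets.
\end{proof}

\begin{lemma}\label{collapse}
Let $n\geq2$. For $\kappa$ close to $2/h$ we have $|Q(v,v)|\le\frac b2\ip vv$ whenever $\ip vE=0$.
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to work in one chart from Lemma \ref{chart} with $\kappa_0=2/h$. Let $\|\cdot\|$ be the product norm, with a fixed Euclidean norm on $V_0$. When $p=0$, the vector $a$ spans the kernel of $\ip{\cdot}{\cdot}_0$. Hence
\[
\ip vz=O(p)\|v\|,\qquad\ip zz=\gamma p+O(p^2),
\]
for a constant $\gamma\geq0$. This constant is the same in all charts, by connectedness.

We claim that $\gamma>0$. Otherwise, by \eqref{Nloc}, the functions $N$ converge locally uniformly on $V\setminus\{0\}$ as $p\to0$. They are plurisubharmonic and homogeneous of degree $2p$. So their limit descends to a plurisubharmonic function on the projective space, and is constant. But its complex Hessian on $V^\circ$ is the form for $\kappa=2/h$, which is nonzero.

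Suppose that $\ip vz=0$. Write $v=v'+cz$, with $v'$ in a fixed complement of the kernel. Then $c=-\ip{v'}z/\ip zz=O(\|v'\|)$ and $\ip vv=\ip{v'}{v'}-O(p)\|v'\|^2$. So $\|v\|^2\le C\ip vv$ for small $p$.

Differentiating Lemma \ref{chart}(1) in $\kappa$ gives $\Omega=\sum\Omega_i-\nabla^2U$, with $U$ as in the previous proof. The last term is bounded, by Lemma \ref{reg}. Proposition \ref{key} for the $W_i$ now gives
\[
pQ(v,v)=\ip{\Omega(v)v}z=p\sum_iQ_i(v_i,v_i)+O(p)\|v\|^2=O(p)\ip vv .
\]
Since $b\to\infty$ as $p\to0$, the lemma follows.
\end{proof}

\begin{proposition}\label{cat0}
For $0\le\kappa<2/h$, the completion $\mathcal C_\kappa$ of the universal cover of $(V^\circ,g)$ is CAT(0).
\end{proposition}

\begin{proof}
The space $\mathcal C_\kappa$ is the Euclidean cone over the completion $Y_\kappa$ of the universal cover of $V^\circ\cap\{N=1\}$. By Berestovskii's theorem \cite[II.3.14]{BH}, we must show that $Y_\kappa$ is CAT(1). For $n=1$ it is a line. Let $n\geq2$, and assume the proposition in lower rank.

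The local fundamental groups along the strata are pure parabolic subgroups, so they inject \cite{vdL}. By Lemma \ref{chart} and \eqref{Nloc}, $Y_\kappa$ is locally isometric to the unit spheres of CAT(0) cones $V_0\times\prod\mathcal C_{\kappa,i}$. Hence it is locally CAT(1). Nearby loops in such a space are homotopic, and every loop is approximated by loops in the dense simply connected part. So $Y_\kappa$ is simply connected. Using inscribed polygons, we see that each rectifiable loop is null-homotopic through loops of bounded length.

By Lemma \ref{complete} and \eqref{flow}, the flow of $X$ identifies the hypersurfaces $\{N=1\}$. By Proposition \ref{key}, the pulled-back metrics $\tilde g_\kappa$ satisfy
\[
-2b\,\tilde g_\kappa\le\partial_\kappa\tilde g_\kappa\le0 .
\]
So the $Y_\kappa$ are one set with a decreasing family of metrics, and Lemma \ref{persist} applies on compact intervals with $\psi_{s,t}=\Id$.

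The tangent space to the hypersurface is $\RI\,iE\oplus E^\perp$, where $E^\perp$ is the Hermitian complement. The form $\operatorname{Re}Q-bg$ respects this splitting and equals $-2bg$ on the first summand. By Lemma \ref{collapse}, $\partial_\kappa\tilde g_\kappa\le-\frac b2\tilde g_\kappa$ near $2/h$. The integral of $b$ diverges there, so all lengths are multiplied by a uniform factor tending to $0$.

An unshrinkable short loop would remain unshrinkable for all larger $\kappa<2/h$, by Lemma \ref{persist}. But a fixed null-homotopy of bounded length eventually consists of short loops. So no such loop exists, and (S2) concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}(1)]
For a disconnected diagram, $\cA_S$ is a spherical join, so we may assume that $W=W_S$ is irreducible. Take $\kappa=0$. The group $A_S=\pi_1(V^\circ/W)$ permutes the lifts of the open real chambers simply transitively. A point of type $J$ in the closure of the base lift has stabilizer $A_J$. So the preimage in $\mathcal C_0$ of the real subspace is the cone over $\cA_S$. Both length structures are pulled back from the closed chamber, and hence agree.

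The maps $x+iy\mapsto x+isy$, for $0<s\le1$, preserve $V^\circ$ and are 1-Lipschitz. Lift this isotopy and let $s\to0$. We obtain a 1-Lipschitz retraction of $\mathcal C_0$ onto the cone over $\cA_S$. That cone is therefore convex, hence CAT(0), and $\cA_S$ is CAT(1).
\end{proof}

\subsection{Opening the dihedral angles}
For $T\subset S$ put $G_T(t)=I-tC_T$. When this matrix is positive definite, it is the Gram matrix of the inward unit normals of a spherical simplex $\sigma(t)$. Let $\cA_T(t)$ be the Artin complex built from $\sigma(t)$. Its links are the $\cA_J(t)$.

If $T$ is connected and $|T|\geq2$, let $1/t_T$ be the largest eigenvalue of $C_T$. Then $G_T(t)$ is positive definite for $0\le t<t_T$. By the Perron--Frobenius theorem, $G_T(t_T)$ has a one-dimensional kernel spanned by a positive vector, and its proper principal submatrices are positive definite.

\begin{proposition}\label{open}
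If $0\le t\le1$ and $G_T(t)$ is positive definite, then $\cA_T(t)$ is CAT(1).
\end{proposition}

\begin{proof}
We use induction on $|T|$. Taking joins, we may assume that $T$ is connected and $|T|\geq2$. The complexes are complete, and locally CAT(1) by the link condition \cite[I.7, II.5]{BH}. Identify $\sigma(t)$ with the set of rays in $\RI_+^T$, for the inner product $G(t)^{-1}$. On compact intervals the resulting metrics satisfy $d_t\le e^{C|t-s|}d_s$.

We construct the maps required by Lemma \ref{persist}. For $t-s\geq0$ small, put
\[
B=\big(I-(t-s)C_TG(s)^{-1}\big)^{1/2}.
\]
This is an isometry from $G(s)^{-1}$ to $G(t)^{-1}$. The matrix $C_TG(s)^{-1}=\sum_js^jC_T^{j+1}$ has nonnegative entries, and by the binomial series so does $I-B$. For a unit vector $x\in\RI_+^T$, let $y$ be the point of $\RI_+^T$ nearest to $Bx$ for $G(t)^{-1}$, and put $\psi_{s,t}(x)=y/|y|$. As $Bx$ is within $O(t-s)$ of the cone, we have $|y|\geq1-C(t-s)^2$. So $\psi_{s,t}$ is $e^{C(t-s)^2}$-Lipschitz.

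This map sends each facet into itself. Indeed, $y=Bx+G(t)\mu$ for some $\mu\geq0$ with $\mu_ky_k=0$ for all $k$. If $x_k=0$, then $(Bx)_k\le0$. The off-diagonal entries of $G(t)$ are nonpositive, so $y_k\le\mu_k$, and thus $y_k=0$. Hence $\psi_{s,t}$ is defined on the whole complex.

Suppose that $\cA_T(t)$ is not CAT(1). By (S2) it contains an unshrinkable loop of length less than some $l<2\pi$. By Lemma \ref{persist}, so does $\cA_T(t')$ whenever $t\le t'\le1$ and $t'<t_T$. If $T$ is spherical, take $t'=1$ to contradict Theorem \ref{curv}(1).

Otherwise $t_T\le1$. As $t'\to t_T$, the simplices $\sigma(t')$, suitably rescaled, converge smoothly to the Euclidean simplex with Gram matrix $G_T(t_T)$. The complex built from that simplex is locally CAT(0), by induction. It is simply connected, being a tree if $|T|=2$. Hence it is CAT(0), and its loops contract without increase of length. The rescaled complexes $\cA_T(t')$ are bi-Lipschitz to it, with constants tending to 1. So for $t'$ near $t_T$ all loops of length less than $l$ are shrinkable, a contradiction.
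\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}(2)]
Since $S$ is indefinite, $|S|\geq3$ and $t_S<1$. Choose $t<1$ slightly larger than $t_S$. Then $G_S(t)$ has signature $(|S|-1,1)$ and nonpositive off-diagonal entries, and its proper principal submatrices are positive definite. It is therefore the Gram matrix of a compact hyperbolic simplex \cite{Vin}. With this simplex, the vertex links of $\cA_S$ are CAT(1) by Proposition \ref{open}. As $\cA_S$ is complete and simply connected, it is CAT($-1$). This completes the proofs of Theorems \ref{curv} and \ref{main}.
\end{proof}

\begin{remark}
The polynomial obtained in Theorem \ref{main} has a very large degree, and the proof gives no information on the optimal one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKP} S. Alexander, V. Kapovitch, A. Petrunin, \emph{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, Amer. Math. Soc., 2024.

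\bibitem{All} D. Allcock, Completions, branched covers, Artin groups, and singularity theory, \emph{Duke Math. J.} 162 (2013).

\bibitem{BP} S. Barr\'e, M. Pichot, The 4-string braid group $B_4$ has property RD and exponential mesoscopic rank, \emph{Bull. Soc. Math. France} 139 (2011).

\bibitem{BM} J. Behrstock, Y. Minsky, Centroids and the rapid decay property in mapping class groups, \emph{J. Lond. Math. Soc.} 84 (2011).

\bibitem{BlP} M. Blufstein, L. Paris, Parabolic subgroups inside parabolic subgroups of Artin groups, \emph{Proc. Amer. Math. Soc.} 151 (2023).

\bibitem{dBP} M. de Borbon, D. Panov, Polyhedral K\"ahler cone metrics on $\CI^n$ singular at hyperplane arrangements, arXiv:2106.13224.

\bibitem{Bow} B. Bowditch, Notes on locally CAT(1) spaces, in \emph{Geometric group theory (Columbus, 1992)}, de Gruyter, 1995.

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

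\bibitem{BS} E. Brieskorn, K. Saito, Artin-Gruppen und Coxeter-Gruppen, \emph{Invent. Math.} 17 (1972).

\bibitem{Ch} R. Charney, The Deligne complex for the four-strand braid group, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem{CD} R. Charney, M. Davis, The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{CP} R. Charney, L. Paris, Convexity of parabolic subgroups in Artin groups, \emph{Bull. Lond. Math. Soc.} 46 (2014).

\bibitem{Cha} I. Chatterji, Introduction to the rapid decay property, arXiv:1604.06387.

\bibitem{CR} I. Chatterji, K. Ruane, Some geometric groups with rapid decay, \emph{Geom. Funct. Anal.} 15 (2005).

\bibitem{CHR} L. Ciobanu, D. Holt, S. Rees, Rapid decay and Baum--Connes for large type Artin groups, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{CHL} W. Couwenberg, G. Heckman, E. Looijenga, Geometric structures on the complement of a projective arrangement, \emph{Publ. Math. IH\'ES} 101 (2005).

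\bibitem{Del} P. Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, \emph{Invent. Math.} 17 (1972).

\bibitem{GP} E. Godelle, L. Paris, $K(\pi,1)$ and word problems for infinite type Artin--Tits groups, and applications to virtual braid groups, \emph{Math. Z.} 272 (2012).

\bibitem{Haa} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, \emph{Invent. Math.} 50 (1979).

\bibitem{Hae} T. Haettel, Lattices, injective metrics and the $K(\pi,1)$ conjecture, \emph{Algebr. Geom. Topol.} 24 (2024).

\bibitem{HH} N. Hoda, J. Huang, From trees to tripods: proof of $K(\pi,1)$ for Artin groups with $ABI$-type spherical parabolics, arXiv:2602.17983.

\bibitem{Jol} P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, \emph{Trans. Amer. Math. Soc.} 317 (1990).

\bibitem{Laf} V. Lafforgue, A proof of property (RD) for cocompact lattices of $\mathrm{SL}(3,\RI)$ and $\mathrm{SL}(3,\CI)$, \emph{J. Lie Theory} 10 (2000).

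\bibitem{Lan} N. Landkof, \emph{Foundations of modern potential theory}, Springer, 1972.

\bibitem{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.

\bibitem{MTY} Q. Ma, S. Tiwari, G. Yu, Decay rate and the Baum--Connes conjecture for high rank cocompact lattices, arXiv:2612.24252.

\bibitem{MS} J. McCammond, R. Sulway, Artin groups of Euclidean type, \emph{Invent. Math.} 210 (2017).

\bibitem{OAI} OpenAI, An Artin group with no geometric CAT(0) action, preprint, 2026, github.com/openai/math.

\bibitem{PP} D. Panov, A. Petrunin, Braid spaces have no geodesic loops, arXiv:2610.27437.

\bibitem{Sap} M. Sapir, The rapid decay property and centroids in groups, arXiv:1405.0757.

\bibitem{Vin} E. Vinberg, Hyperbolic reflection groups, \emph{Russian Math. Surveys} 40 (1985).

\end{thebibliography}

\end{document}
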